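\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cores}{cores}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cX}{\mathscr{X}}
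\newcommand{\llpar}{(\negthinspace(}
\newcommand{\rrpar}{)\negthinspace)}

\title[Special quartics and stable rationality]{Special quartics, cubic fibrations\\ and stable rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a very general quartic hypersurface containing a linear subspace of codimension two in $\PP^{n+1}$ is not retract rational, and hence stably irrational, for every $n\geq 3$. The same degeneration decides the stable rationality of very general ample divisors in all projective bundles over the line, and in particular of all bidegrees in $\PP^1\times\PP^n$. The main ingredient is a degenerate fiber with a component that maps onto an elliptic curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A variety is \emph{stably rational} if its product with some projective space is rational. It is then also \emph{retract rational}: the identity of a dense open subset factors through an open subset of an affine space. Starting with the work of Voisin \cite{Vo}, degeneration arguments have shown that many Fano hypersurfaces have neither property \cite{CTP,To,Sc}. Nicaise and Ottem \cite{NO} proved by means of tropical degenerations that a very general quartic fivefold is stably irrational. They also settled all bidegrees in $\PP^1\times\PP^n$ for $n\leq 4$ \cite[Theorem 6.3]{NO}. Here the essential case is bidegree $(2,3)$, which Krylov and Okada had treated for $n=3$ \cite{KO}.

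For very general hypersurfaces of degree at least $4$ the problem has since been solved. After the results in \cite{LS,Ot}, Hotchkiss \cite{Ho} treated all degrees $d\geq 5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} treated quartics, in every dimension. Products of projective spaces were studied further in \cite{FL,LX}. In particular, Liang and Xu \cite{LX} cover all multidegrees with entries at least $4$, bidegree $(2,3)$ in $\PP^n\times \PP^n$, and bidegrees $(2,b)$ in $\PP^1\times \PP^n$ under a condition on $n$ in terms of $b$. To our knowledge, these results do not reach fibrations in cubic hypersurfaces of large dimension over the line.

In this paper we show that the stable irrationality of quartics persists on a much smaller family, whose members are birational to such fibrations. We obtain the following results, for all $n\geq 3$ and in characteristic different from $2$ and $3$.
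\begin{itemize}
\item A very general quartic in $\PP^{n+1}$ that contains a given linear subspace of codimension at least $2$ is not retract rational. The same holds in degree $d\geq 4$ with multiplicity at most $d-3$ along the subspace. In codimension $2$ this bound is optimal (Theorem \ref{theo:quartic}).
\item A very general divisor of bidegree $(a,b)$ in $\PP^1\times\PP^n$, with $a,b\geq 1$, is rational if $a=1$ or $b\leq 2$, and is not retract rational otherwise. This removes the restriction $n\leq 4$ from \cite[Theorem 6.3]{NO}. More generally, we settle every ample linear system on every $\PP^n$-bundle over $\PP^1$ (Theorem \ref{theo:bundle}).
\item A very general divisor of bidegree $(a,b)$ in $\PP^l\times \PP^m$ is not retract rational if $a\geq 2$, $b\geq 3$ and $m\geq l+3$ (Proposition \ref{prop:product}).
\end{itemize}
The first two items are instances of one statement on Newton polytopes. For $m\in \R^n$ we write $|m|=m_1+\ldots+m_n$, and we set
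$$\Pi_n=\{(i,m)\in \R_{\geq 0}\times \R^n_{\geq 0}\ \mid\ |m|\leq 3,\ \ 2\leq i+|m|\leq 4\}.$$
This is the Newton polytope of a general quartic in $\PP^{n+1}$ that contains a linear subspace of codimension $2$ and has a double point outside it.

\begin{theo}\label{theo:main}
Let $n\geq 3$, and let $\Delta$ be a lattice polytope in $\R^{n+1}$ that contains $\Pi_n$. Then a very general hypersurface in $\Gm^{n+1}$ with Newton polytope $\Delta$ is not retract rational. In particular, it is stably irrational.
\end{theo}

The proof starts from a quartic threefold that contains a plane and is singular along an elliptic curve $B$. Rescaling the normal directions to $B$ produces a degeneration whose special fiber has a component fibered over $B$. Rational curves in this component cannot leave their fiber. It is therefore enough to find an obstruction for the generic fiber, over the \emph{non-closed} field $k(B)$. This fiber is an open subset of a cubic hypersurface whose equation contains the chain $\varepsilon x_1^2+x_1x_2^2+\ldots+x_{j-1}x_j^2$, where $\varepsilon$ is a local parameter on $B$. We prove that its generic point is non-zero in the Chow group by removing the variables of the chain one at a time.

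Several ideas come from earlier work. The rescaling of normal directions along a non-linear singular locus is used in \cite{BBPZ}. The specialization of $R$-equivalence is due to Koll\'ar \cite{Ko} and Madore \cite{Ma}, and it was applied to retract rationality in \cite{CTP,CT}. Colliot-Th\'el\`ene \cite{CT} constructed stably irrational cubics over iterated Laurent series fields; we need a single parameter in all dimensions. The class of the generic point on an open variety is the invariant studied in \cite{LS}. Our induction step is modeled on the ramification class of an involution, which underlies Rost's degree formula (see \cite{Me}). The weights $1,2,4,\ldots$ of the chain appear in \cite{KPT}.

Our argument does not exclude a decomposition of the diagonal on the hypersurfaces in Theorem \ref{theo:main}. Nor does it extend the theorem of \cite{NO} on intersections of a quadric and a cubic to all dimensions; see Remark \ref{rema:limits}.

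Section \ref{sec:spec} contains the obstruction to retract rationality. Section \ref{sec:chain}, the main technical part, treats the cubics over a non-closed field. We construct the degeneration and prove Theorem \ref{theo:main} in Section \ref{sec:degen}. The applications follow in Sections \ref{sec:hyp} and \ref{sec:prod}.

\medskip
\noindent{\bf Notations.} Throughout, $k$ is an uncountable algebraically closed field of characteristic different from $2$ and $3$, and $R=k[[\tau]]$. Varieties are integral, and subvarieties are closed. For a Laurent polynomial $g$, we write $Z^o(g)$ for its zero scheme in the torus. We call $g=\sum_{m\in \Delta\cap \Z^{n+1}}c_mx^m$, or $Z^o(g)$, \emph{very general} with Newton polytope $\Delta$ if the $c_m$ are algebraically independent over the prime field. This excludes countably many hypersurfaces in the space of coefficients.

\section{Specialization and retract rationality}\label{sec:spec}
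\subsection{Chains of rational curves}
We recall the specialization of $R$-equivalence \cite{Ko,Ma}, together with its proof.

\begin{lemm}\label{lemm:chain}
Let $\cO$ be a discrete valuation ring with fraction field $L$ and residue field $\kappa$. Let $\cX$ be a projective $\cO$-scheme, and let $\gamma\colon \PP^1_L\to \cX_L$ be an $L$-morphism. Then there are points $p_0,\ldots,p_r$ in $\cX(\kappa)$ and $\kappa$-morphisms $\gamma_i\colon \PP^1_\kappa\to \cX_\kappa$ with $\gamma_i(0)=p_{i-1}$ and $\gamma_i(\infty)=p_i$, such that $p_0$ and $p_r$ are the reductions of $\gamma(0)$ and $\gamma(\infty)$.
\end{lemm}
\begin{proof}
The map $\gamma$ extends to a morphism $S\to \cX$, where $S$ is obtained from $\PP^1_{\cO}$ by finitely many blow-ups at closed points \cite[Theorem 9.2.7]{Liu}. It suffices to show that any two $\kappa$-points of $S$ are joined by a chain of $\kappa$-morphisms $\PP^1_\kappa\to S_\kappa$. This holds for $\PP^1_{\cO}$, and it is preserved by each blow-up. Indeed, non-constant maps from $\PP^1_\kappa$ lift to the blow-up, and the exceptional curve is either isomorphic to $\PP^1_\kappa$ or has no $\kappa$-point.
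\end{proof}

\subsection{The obstruction}
Let $Y$ be a variety over a field $K$, not necessarily proper. We denote by $\delta_Y\in \CH_0(Y_{K(Y)})$ the class of its generic point. If $Y$ is geometrically integral and $\delta_Y=0$, then $\delta_{Y_{K'}}=0$ for every extension $K'$ of $K$, by flat pullback.

\begin{theo}\label{theo:obstruction}
Let $\cU$ be a smooth quasi-projective $R$-scheme whose generic fiber $X$ and special fiber $U$ are geometrically integral. Let $U\to B$ be a dominant morphism to a smooth projective $k$-curve of positive genus, with generic fiber $Y$ over $k(B)$. If $\delta_Y\neq 0$, then $X$ is not retract rational over an algebraic closure of $k\llpar\tau\rrpar$.
\end{theo}
\begin{proof}
Suppose the contrary. We replace $R$ by its integral closure in a finite extension $F$ of $k\llpar\tau\rrpar$, which does not change $U$. We may then assume that there are a dense open $X^o\subset X$, an open $\Omega\subset \A^N_F$, and morphisms $X^o\to \Omega\to X^o$ whose composition is the identity.

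Let $\cX$ be a projective $R$-scheme containing $\cU$ as an open subscheme. Let $\cO$ be the local ring of $\cU$ at the generic point of $U$. Its fraction field is $L=F(X)$, and its residue field is $\kappa=k(U)$, the function field of $Y$. We join the image in $\Omega(L)$ of the generic point of $X$ to a point of $\Omega(F)$ by a line. This yields a morphism $\gamma\colon \PP^1_L\to \cX_L$ such that $\gamma(0)$ is the generic point and $\gamma(\infty)$ is defined over $F$. Applying Lemma \ref{lemm:chain} to $\cX\times_R\cO$, we obtain points $p_i$ and maps $\gamma_i$, where $p_0$ is the generic point of $U$ and $p_r$ is defined over $k$.

The scheme $Y_\kappa$ is the fiber of $U_\kappa\to B_\kappa$ over the image of $p_0$. It is closed in $U_\kappa$, and it contains $p_0$ but not $p_r$. Let $e$ be the smallest index such that $p_e\notin Y_\kappa$. For $1\leq i\leq e$, the open subset $C_i=\gamma_i^{-1}(U_\kappa)$ of $\PP^1_\kappa$ contains $0$ and is proper over $U_\kappa$. Its map to $B_\kappa$ is constant, because $B$ has positive genus. Hence $\gamma_i$ restricts to a proper morphism $C_i\to Y_\kappa$.

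We push forward the divisor of the standard coordinate on $C_i$. For $i<e$ this gives $[p_{i-1}]=[p_i]$ in $\CH_0(Y_\kappa)$. For $i=e$ we have $\infty\notin C_e$, so it gives $[p_{e-1}]=0$. Thus $\delta_Y=[p_0]=0$, a contradiction.
\end{proof}

\section{Zero-cycles on cubics over a non-closed field}\label{sec:chain}
\subsection{The cubics $Y_j$}
Let $K$ be the algebraic closure of $k(\varepsilon)$ in $k\llpar\varepsilon\rrpar$. For $j\geq 0$, we consider the open subset $u^2-\varepsilon v^2\neq 0$ of $\A^3_K\times \Gm^j$, with coordinates $(u,v,w,x_1,\ldots,x_j)$. In it we define the hypersurfaces
\begin{align*}
Y_0\colon&\quad u^2-\varepsilon v^2=w^3+1,\\
Y_j\colon&\quad x_j(u^2-\varepsilon v^2)=w^3+1-\varepsilon x_1^2-\sum_{i=2}^jx_{i-1}x_i^2\qquad (j\geq 1).
\end{align*}
They are smooth, geometrically integral, and defined over $k(\varepsilon)$.

\begin{theo}\label{theo:cubic}
For every $j\geq 0$, we have $\delta_{Y_j}\neq 0$.
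\end{theo}

The case $j=0$ is the classical Brauer obstruction on a Ch\^atelet surface.

\begin{proof}[Proof for $j=0$]
Set $Y=Y_0$ and $L=K(Y)$. The symbol $\alpha=(\varepsilon,w+1)$ defines a class in $\Br(Y)$. At every point of $Y$ it agrees with $(\varepsilon,w^2-w+1)$, since $w^3+1$ is a norm. The kernel of $\Br K(w)\to \Br L$ is generated by $(\varepsilon,w^3+1)$, so a comparison of residues at the roots of $w^3+1$ shows that $\alpha\neq 0$ in $\Br L$. It remains to show that the map $p\mapsto \cores_{L(p)/L}\alpha(p)$ on closed points of $Y_L$ respects rational equivalence.

Let $C$ be a curve in $Y_L$ and let $\varphi\in L(C)^\times$. The corestrictions of the residues of $\alpha\cup(\varphi)$ at all places of $L(C)/L$ add up to zero, by Weil reciprocity. It therefore suffices to check that $\alpha$ vanishes over the completion at each place without center on $C$. This is clear if $\varepsilon$ is a square in the residue field. Otherwise we have $\ord(w^3+1)=2\min\{\ord u,\ord v\}$, and the absence of a center means that $w^3+1$ is not a unit. If $w$ has a pole or reduces to $-1$, then $w^2-w+1$ is a square in the completion. If $w$ reduces to another root of $w^3+1$, then $w+1$ is a square.
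\end{proof}

\subsection{Twisted self-products}
Let $j\geq 1$. We let $A_j=\A^1_k\times\Gm^j$, with coordinates $(w,m_1,\ldots,m_j)$; here $m_i$ stands for the $i$-th monomial in the chain. We set
$$f_j=w^3+1-m_1-\ldots-m_j,\qquad V_j=\{f_j=0\}\subset A_j.$$
Then $V_j$ is a variety of dimension $j$, and the equation $m_{j+1}=f_j$ identifies $V_{j+1}$ with $A_j\setminus V_j$.

Let $\Gamma_j$ be the subvariety of $A_j\times A_j\times \Gm^j$, with coordinates $(w,m)$, $(w',m')$ and $(\rho_1,\ldots,\rho_j)$, defined by
$$m_i=m_i'\,\rho_{i-1}\,\rho_i^2\qquad (1\leq i\leq j),$$
where $\rho_0=1$. We denote the two projections to $A_j$ by $p$ and $p'$. Each of them identifies $\Gamma_j$ with $A_j\times(\A^1\times \Gm^j)$. We write
$$f=f_j\circ p,\qquad f'=f_j\circ p',\qquad T_j=\{f=f'=0\},\qquad \Gamma_j^o=\{ff'\neq 0\}.$$
The \emph{diagonal} $I_j\cong V_j$ is the subvariety of $T_j$ where $w=w'$ and all $\rho_i$ are equal to $1$. Finally, let $\pi\colon Q_j\to \Gamma_j^o$ be the conic bundle in $\Gamma_j^o\times \PP^2$ given by
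\begin{equation}\label{eq:conic}
f\,\zeta_0^2=f'\rho_j\,(\zeta_1^2-m_1'\zeta_2^2).
\end{equation}
Setting $\rho_{j+1}=\zeta_1/\zeta_0$, we identify the closed subscheme $\{\zeta_2=0\}$ of $Q_j$ with $T_{j+1}$. This identification respects both projections to $V_{j+1}=A_j\setminus V_j$.

\begin{defi}
A $j$-dimensional subvariety $Z$ of $T_j$ is \emph{negligible} if $m_1'$ is a square in $k(Z)$, or if one of the projections $Z\to V_j$ is not dominant. We denote by $C(T_j)$ the quotient of $\CH_j(T_j)/2$ by the classes of negligible subvarieties. We define negligible $(j+1)$-dimensional subvarieties of $Q_j$ in the same way, using the projections to $V_{j+1}$, and we denote the corresponding quotient of $\CH_{j+1}(Q_j)/2$ by $C(Q_j)$.
\end{defi}

The inclusion of $T_{j+1}$ in $Q_j$ induces a homomorphism $C(T_{j+1})\to C(Q_j)$.

\begin{lemm}\label{lemm:base}
The class of $I_1$ in $C(T_1)$ is non-zero.
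\end{lemm}
\begin{proof}
Let $E$ be the elliptic curve $x^2=w^3+1$, and let $E^o$ be the affine part where $x\neq 0$. Setting $\rho_1=x/x'$, we identify $E^o\times E^o$ with the \'etale double cover of $T_1$ obtained by extracting a square root of $m_1'$. The covering involution is $\iota=(-1,-1)$. Pullback, followed by the action of divisorial correspondences, gives a homomorphism
$$\CH_1(T_1)\to \CH_1(E^o\times E^o)\to \End(E).$$
The second map is well defined because fibers of the two projections of $E\times E$ act as zero. For the same reason, a curve in $T_1$ with a non-dominant projection is sent to zero. A curve on which $m_1'$ is a square pulls back to a cycle $Z+\iota(Z)$, whose two terms induce the same endomorphism. We thus obtain a map $C(T_1)\to \End(E)/2$. It sends $I_1$ to the identity, which is not divisible by $2$.
\end{proof}

\subsection{The residue homomorphism}
We fix $j\geq 1$. Let $\lambda$ be the homomorphism from the group of $j$-cycles on $\Gamma_j$ to $C(T_j)$ that sends a subvariety to its class if it lies in $T_j$, and to zero otherwise. For a variety $D$ of dimension $j+1$ with a finite morphism $g\colon D\to \Gamma_j$, we define a homomorphism
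$$\lambda_D\colon k(D)^\times\to C(T_j),\quad \chi\mapsto \lambda(g_*\dv\chi).$$
A non-zero rational function on a variety over $\Gamma_j$ will be called a \emph{norm} if it has the form $a^2-m_1'b^2$. If $m_1'$ is a square in the function field, then every non-zero function is a norm.

\begin{lemm}\label{lemm:vanish}
We have $\lambda_D(\chi)=0$ in each of the following cases:
\begin{enumerate}
\item\label{it:norm} $\chi$ is a norm;
\item\label{it:both} $f$ and $f'$ vanish on $D$;
\item\label{it:one} exactly one of $f$ and $f'$ vanishes on $D$, and $\chi$ is the other one.
\end{enumerate}
\end{lemm}
\begin{proof}
\eqref{it:norm} We may assume that $D$ is normal. Let $Z$ be a prime divisor along which $\chi$ has odd order. Since $m_1'$ is a unit, it is a square in $k(Z)$. Hence either $Z\to g(Z)$ has even degree, or $m_1'$ is a square in $k(g(Z))$. In both cases $\lambda(g_*[Z])=0$.

\eqref{it:both} The cycle $g_*\dv\chi$ is rationally equivalent to zero on $T_j$.

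\eqref{it:one} Suppose that $f'$ vanishes on $D$. The scheme $T_j$ is the Cartier divisor $f=0$ on
$$H=\{f'=0\}\cong V_j\times (\A^1\times \Gm^j),$$
and $g_*\dv(f)$ represents the image of $g_*[D]$ under the Gysin map $\CH_{j+1}(H)\to \CH_j(T_j)$. As $H$ is open in $V_j\times \A^{j+1}$, the group $\CH_{j+1}(H)$ is generated by fibers of $p'$ over closed points of $V_j$. Their images in $C(T_j)$ vanish, because $\dim V_j>0$. If $f$ vanishes on $D$, we use $p$ instead of $p'$.
\end{proof}

\begin{prop}\label{prop:residue}
There is a homomorphism $\partial\colon C(Q_j)\to C(T_j)$ that sends $I_{j+1}$ to $I_j$.
\end{prop}
\begin{proof}
For a $(j+1)$-dimensional subvariety $D$ of $\Gamma_j^o$, with closure $\overline D$ in $\Gamma_j$, we set $\beta(D)=\lambda_{\overline D}(f')$. On $(j+1)$-cycles of $Q_j$ we define $\partial=\beta\circ \pi_*$. The map $\pi$ embeds $I_{j+1}$ as an open subset of the diagonal copy of $A_j$ in $\Gamma_j$, on which $f'$ has divisor $I_j$. Thus $\partial(I_{j+1})=I_j$.

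We first show that $\partial$ kills every negligible subvariety $W$ of $Q_j$. We may assume that $\pi|_W$ is generically finite. Then $\partial(W)=\lambda_{D}(f')$, where $D$ is the normalization in $k(W)$ of the closure of $\pi(W)$ in $\Gamma_j$. If $m_1'$ is a square in $k(W)$, this vanishes by Lemma \ref{lemm:vanish}\eqref{it:norm}. Otherwise, the closure of one of the projections of $D$ is an irreducible proper closed subset of $A_j$ that is not contained in the divisor $V_j$. This subset cannot contain $V_j$. So all $j$-dimensional subvarieties of $T_j$ in the image of $D$ are negligible, and again $\partial(W)=0$.

It remains to show that $\partial(\dv\varphi)=0$ for every subvariety $S$ of $Q_j$ of dimension $j+2$ and every $\varphi\in k(S)^\times$. If $\pi|_S$ is not generically finite, then $\pi_*\dv\varphi=0$ by \cite[Proposition 1.4]{Fu}. Otherwise, let $\widetilde S$ be the normalization in $k(S)$ of the closure of $\pi(S)$ in $\Gamma_j$. By the same proposition,
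\begin{equation}\label{eq:sum}
\partial(\dv\varphi)=\sum_{D}\ord_D(\varphi)\,\lambda_D(f'),
\end{equation}
where $D$ runs through the prime divisors of $\widetilde S$ on which $ff'$ does not vanish identically. By \eqref{eq:conic}, we have $f=f'\rho_j\psi$ in $k(S)$ for some norm $\psi$. This also holds if $\zeta_0$ vanishes on $S$, because $m_1'$ is then a square in $k(S)$.

For any prime divisor $D$ of $\widetilde S$ and any $\chi\in k(S)^\times$, let $\{\varphi,\chi\}_D\in k(D)^\times$ be the tame symbol. Up to sign, it is the residue class of $\chi^{\ord_D\varphi}/\varphi^{\ord_D\chi}$. The cycle $\sum_D\dv\{\varphi,f'\}_D$ on $\widetilde S$ is zero; this is the identity $d\circ d=0$ in the Gersten complex of Milnor $K$-theory \cite[Lemma 3.3]{Ro}. Hence
\begin{equation}\label{eq:recip}
\sum_D\lambda_D(\{\varphi,f'\}_D)=0,
\end{equation}
where $D$ now runs through all prime divisors of $\widetilde S$. The divisors on which neither $f$ nor $f'$ vanishes contribute the right hand side of \eqref{eq:sum}. We claim that all other terms are zero.

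If both $f$ and $f'$ vanish on $D$, this follows from Lemma \ref{lemm:vanish}\eqref{it:both}. If only $f$ vanishes, then $\{\varphi,f'\}_D$ is a power of $f'$, and Lemma \ref{lemm:vanish}\eqref{it:one} applies. Suppose that only $f'$ vanishes. We write
$$\{\varphi,f'\}_D=\{\varphi,f\}_D\cdot\{\varphi,\rho_j\}_D^{-1}\cdot\{\varphi,\psi\}_D^{-1}.$$
The first factor is a power of $f$, so it is killed by $\lambda_D$, by Lemma \ref{lemm:vanish}\eqref{it:one}. The second is a unit on $D$. The third is a norm. This is automatic if $m_1'$ is a square in $k(D)$. If not, then $\psi$ is the product of a square and a unit $a^2-m_1'b^2$ with $a$ and $b$ in the local ring of $D$, and the assertion follows from the formula for the tame symbol. Lemma \ref{lemm:vanish}\eqref{it:norm} now proves the claim, and \eqref{eq:recip} gives $\partial(\dv\varphi)=0$.
\end{proof}

\begin{coro}\label{coro:nonzero}
Let $j\geq 1$ and $\kappa=k(A_j)$. Let $Z$ be the generic fiber of $p'\colon Q_j\cap\{\zeta_0\neq 0\}\to A_j$, and let $z\in Z(\kappa)$ be the point defined by $I_{j+1}$. Then $[z]\neq 0$ in $\CH_0(Z)$.
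\end{coro}
\begin{proof}
The composition $C(T_{j+1})\to C(Q_j)\to C(T_j)$ sends $I_{j+1}$ to $I_j$. By induction from Lemma \ref{lemm:base}, the class of $I_{j+1}$ is non-zero in both $C(T_{j+1})$ and $C(Q_j)$. By localization, $\CH_0(Z)$ is the quotient of $\CH_{j+1}(Q_j)$ by the subvarieties that lie in $\{\zeta_0=0\}$ or do not dominate $A_j$ under $p'$. All of these are negligible.
\end{proof}

\subsection{Proof of Theorem \ref{theo:cubic} for $j\geq 1$}
Let $L=K(Y_j)$, and denote the coordinates of the generic point by $u',v',w',x_i'\in L$. We set
$$x_0'=\varepsilon,\qquad m_i'=x_{i-1}'x_i'^2,\qquad \kappa=k(w',m_1',\ldots,m_j'),\qquad r=\frac{v'}{u'x_1'}.$$
The equation of $Y_j$ reads $x_j'u'^2(1-m_1'r^2)=f_j(w',m')$. Together with $x_{i-1}'=m_i'/x_i'^2$, it expresses each $x_i'$ as the product of an element of $\kappa(r)^\times$ and a power of $u'$. In particular,
$$\varepsilon=\mu\,\sigma^{2^{j+1}},\qquad\text{where }\mu\in \kappa(r)^\times\text{ and }\sigma=u'^{\,(-1)^{j+1}}.$$
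It follows that $k(\varepsilon)(Y_j)=\kappa(r,\sigma)$. This field has transcendence degree $j+3$ over $k$, so the elements $w',m_1',\ldots,m_j',r,\sigma$ are algebraically independent. Thus we can identify $\kappa$ with $k(A_j)$.

Let $Z$ and $z$ be as in Corollary \ref{coro:nonzero}, and normalize $\zeta_0=1$. The substitution
$$x_i=\rho_ix_i',\qquad u+v\sqrt{\varepsilon}=(\zeta_1+\zeta_2x_1'\sqrt{\varepsilon})(u'+v'\sqrt{\varepsilon})$$
defines an isomorphism $Z_L\to (Y_j)_L$ that sends $z$ to the generic point. So it suffices to prove that $\CH_0(Z)\to \CH_0(Z_L)$ is injective.

We have $L=K\otimes_{k(\varepsilon)}\kappa(r,\sigma)$. Substituting $\mu\sigma^{2^{j+1}}$ for $\varepsilon$ in Laurent series, we obtain $\kappa$-embeddings
$$L\subset \kappa(r)\llpar\sigma\rrpar\subset \kappa\llpar r\rrpar\llpar\sigma\rrpar.$$
Extension of scalars to a Laurent series field is injective on Chow groups, because the specialization map \cite[\S20.3]{Fu} is a left inverse. Applying this twice completes the proof.\qed

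\section{A stably irrational polytope}\label{sec:degen}
\subsection{A quartic threefold singular along an elliptic curve}
Let $\omega\in k$ be a primitive cube root of unity. In the ring $k[t,y,y_1,y_2]$ we set
$$\ell=y_1+ty_2,\qquad \ell'=y_1+\omega ty_2,\qquad h=y^2-3t,\qquad q=t(t-3),$$
and
\begin{equation}\label{eq:Phi}
\begin{split}
\Phi={}&3(1-\omega)y_1^2y_2+3(1-\omega^2)ty_1y_2^2\\
&+6\ell^2-3\bigl(h+(t-3)y\bigr)\ell+(t-3)(yh+q).
\end{split}
\end{equation}
This polynomial has total degree $4$, and degree $3$ in $(y,y_1,y_2)$.

\begin{lemm}\label{lemm:identity}
Set $\phi=yh-q$ and $\nu=\ell-h$. Then
\begin{equation}\label{eq:identity}
t\,\Phi=\phi^2+3y\phi\nu+3(y^2-t)\nu^2+\nu^3-\ell'^3.
\end{equation}
The equation $\phi(t,y)=0$ defines the affine part of an elliptic curve $B$. Both $t-1$ and $c=12t-3y^2$ are local parameters on $B$ at the point $(t,y)=(1,-2)$.
\end{lemm}
\begin{proof}
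The first line of \eqref{eq:Phi} equals $(\ell^3-\ell'^3)/t$. Expanding in powers of $\ell$, we find that both sides of \eqref{eq:identity} are equal to
$$\ell^3+6t\ell^2-3(th+qy)\ell+q(yh+q)-\ell'^3.$$
The equation $\phi=0$ is the Weierstrass equation $t^2+3yt-3t=y^3$, of discriminant $-2^2\cdot 3^6$. At $(1,-2)$ we have $\partial\phi/\partial t=7$ and $\partial\phi/\partial y=9$. Hence $t-1$ is a local parameter, and $c$ vanishes with $dc/dt=8/3$.
\end{proof}

Geometrically, the general fiber of $\{\Phi=0\}$ over the $t$-line is a cubic surface with three $A_2$-points, and these points sweep out the curve $B$.

Let $o$ be the point of $\A^4_k$ where $t=3$, $y=0$ and $\nu=\ell'=0$. Then $\phi(o)=0$, so $\Phi$ vanishes to order at least $2$ at $o$, by \eqref{eq:identity}.

We now fix $n\geq 3$, set $j=n-3$, and introduce further variables $z_0,\ldots,z_{j-1}$. From now on, supports and Newton polytopes are taken with respect to the coordinates
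$$s=t-3,\qquad (\eta_1,\ldots,\eta_n)=\bigl(y,\ y_1-y_1(o),\ y_2-y_2(o),\ z_0,\ldots,z_{j-1}\bigr).$$
We put $z_j=s$ and define
$$G=z_0^3\quad\text{if }j=0,\qquad G=z_0^3-(t-1)z_0z_1^2-\sum_{i=2}^jz_{i-1}z_i^2\quad\text{if }j\geq 1.$$

\subsection{The degeneration}
\begin{prop}\label{prop:degen}
Let $\Delta$ be a lattice polytope in $\R^{n+1}$ whose lattice points affinely generate $\Z^{n+1}$. Assume that $\Delta$ contains the supports of $\Phi$ and of $s^eG$, for some integer $e$. Then a very general hypersurface with Newton polytope $\Delta$ is not retract rational.
\end{prop}
\begin{proof}
Let $g$ be a very general Laurent polynomial over $k$ with Newton polytope $\Delta$, and set
$$\widetilde g=\tau^{-6}\Phi-s^eG+\tau g.$$
The coefficients of $\Phi$ and $G$ are algebraic over the prime field. Hence $\widetilde g$ is very general over $k\llpar\tau\rrpar$, with Newton polytope $\Delta$. By Bertini's theorem, $Z^o(\widetilde g)$ is geometrically integral. If $Z^o(g)$ is retract rational, then it is so over a finitely generated subfield of $k$ containing the coefficients of $g$. We can embed this subfield in an algebraic closure of $k\llpar\tau\rrpar$ in such a way that $g$ is sent to $\widetilde g$. It therefore suffices to show that $Z^o(\widetilde g)$ is not retract rational over this algebraic closure.

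We construct a model to which Theorem \ref{theo:obstruction} applies. Consider the ring
$$\cA_0=R[t^{\pm 1},y,u,v,w,z_0,\ldots,z_{j-1}]\big/\bigl(\phi(t,y)-\tau^3(u-3yv)\bigr).$$
Since $(1-\omega)t$ is a unit, there are unique elements $y_1,y_2$ in $\cA_0$ such that
$$\nu=2\tau^3v,\qquad \ell'=\tau^2w.$$
This identifies $\cA_0[1/\tau]$ with $k\llpar\tau\rrpar[s,\eta_1,\ldots,\eta_n][1/t]$. Equation \eqref{eq:identity} becomes
\begin{equation}\label{eq:rescaled}
\tau^{-6}\,t\,\Phi=u^2-cv^2-w^3+8\tau^3v^3.
\end{equation}
Let $\cA$ be the ring obtained from $\cA_0$ by inverting $s,\eta_1,\ldots,\eta_n$ and $u^2-cv^2$. Then $\widetilde g$ lies in $\cA$, and the generic fiber of $\Spec \cA/(\widetilde g)$ is open in $Z^o(\widetilde g)$.

Modulo $\tau$ we have $y_1=-\omega h/(1-\omega)$ and $y_2=h/((1-\omega)t)$. The functions $y$, $t$ and $h$ on $B$ have poles of order $2$, $3$ and $4$ at infinity. Hence $s,\eta_1,\eta_2,\eta_3$ reduce to non-constant functions on $B$. By \eqref{eq:rescaled}, the special fiber $U$ of $\Spec\cA/(\widetilde g)$ is thus the subscheme of $B^o\times\A^3\times\Gm^j$ defined by
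\begin{equation}\label{eq:special}
u^2-cv^2=w^3+ts^eG,\qquad u^2-cv^2\neq 0,
\end{equation}
for some dense open subset $B^o$ of $B$. The partial derivatives of this equation with respect to $u$ and $v$ have no common zero on $U$. So $U$ is smooth over $B^o$, and by the Jacobian criterion it is contained in the locus $\cU$ where $\Spec \cA/(\widetilde g)$ is smooth over $R$.

Let $Y$ be the generic fiber of $U\to B$. Expansion in $\varepsilon=t-1$ at the point $(1,-2)$ embeds $k(B)$ in the field $K$ of Section \ref{sec:chain}. The functions $t$, $s$ and $c/\varepsilon$ are units at this point, by Lemma \ref{lemm:identity}, so they have square roots and cube roots in $K$. After rescaling $u$, $v$ and $w$, equation \eqref{eq:special} takes the form
$$u^2-\varepsilon v^2=w^3+G.$$
If $j=0$, then $G=s^3$, and a further rescaling gives $Y_K\cong Y_0$. If $j\geq 1$, we divide by $z_0^3$ and use the coordinates
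$$\frac{u}{z_0\sqrt s},\qquad \frac{v}{z_0\sqrt s},\qquad \frac{w}{z_0},\qquad x_i=\frac{z_i}{z_0}\quad(1\leq i\leq j).$$
As $z_j=s$, they define an isomorphism $Y_K\cong Y_j$. In particular, $U$ is integral. Theorem \ref{theo:cubic} implies that $\delta_Y\neq 0$, and we conclude by applying Theorem \ref{theo:obstruction} to $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The polynomials $\Phi$ and $G$ have total degree at most $4$, have degree at most $3$ in $(\eta_1,\ldots,\eta_n)$, and vanish to order at least $2$ at the origin. So their supports lie in $\Pi_n$. This polytope also contains the exponents of $s^2,s^3,s^2\eta_1,\ldots,s^2\eta_n$, which affinely generate $\Z^{n+1}$. The theorem follows from Proposition \ref{prop:degen} with $e=0$.
\end{proof}

\section{Hypersurfaces in projective space}\label{sec:hyp}
\begin{theo}\label{theo:quartic}
Let $n\geq 3$ and $d\geq 4$, and let $\Lambda$ be a linear subspace of codimension at least $2$ in $\PP^{n+1}_k$. Let $X$ be very general among the hypersurfaces of degree $d$ with multiplicity at least $\mu$ along $\Lambda$, where $0\leq \mu\leq d-1$.
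\begin{enumerate}
\item If $\mu\leq d-3$, then $X$ is not retract rational.
\item If $\mu\geq d-2$ and $\Lambda$ has codimension $2$, then $X$ is rational.
\end{enumerate}
\end{theo}
\begin{proof}
(1) We choose homogeneous coordinates $X_0,\ldots,X_{n+1}$ such that $\Lambda$ is a coordinate subspace contained in $\{X_0=X_1=0\}$. We set $s=X_1/X_0$ and $\eta_i=X_{i+1}/X_0$. For a lattice point $(i,m)$ of $\Pi_n$, the homogenization of $s^i\eta^m$ in degree $d$ has degree $d-|m|\ge d-3$ in $(X_0,X_1)$. Hence the Newton polytope of $X$ contains $\Pi_n$, and Theorem \ref{theo:main} applies.

(2) The generic fiber of the projection from $\Lambda$ is a hyperplane or a smooth quadric of positive dimension over $k(\PP^1)$. It is rational, by Tsen's theorem.
\end{proof}

Taking $d=4$ and $\mu=1$, we obtain the following statement. Note that the quartics in it are smooth when $\dim\Lambda\leq n/2$.

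\begin{coro}\label{coro:quartic}
Let $n\geq 3$. A very general quartic $n$-fold containing a linear space $\Lambda$ of any given dimension at most $n-1$ is stably irrational. In particular, this holds for quartic fivefolds containing a $\PP^2$, a $\PP^3$ or a $\PP^4$.\qed
\end{coro}

\section{Hypersurfaces in projective bundles and products}\label{sec:prod}
\subsection{Projective bundles over the line}
\begin{theo}\label{theo:bundle}
Let $P$ be a $\PP^n$-bundle over $\PP^1_k$, with $n\geq 3$. Let $\mathcal L$ be an ample line bundle on $P$ of degree $b$ on the fibers, and let $X$ be a very general member of $|\mathcal L|$. Then $X$ is rational if $b\leq 2$, or if $(P,\mathcal L)\cong(\PP^1\times\PP^n,\cO(1,b))$. In all other cases, $X$ is not retract rational.
\end{theo}
\begin{proof}
If $b\leq 2$, then $X$ is rational by Tsen's theorem. A general divisor of bidegree $(1,b)$ projects birationally onto $\PP^n$. We exclude these cases from now on.

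We write
$$P=\mathrm{Proj}\,\mathrm{Sym}\bigl(\cO(a_0)\oplus\ldots\oplus\cO(a_n)\bigr),\qquad a_0\geq\ldots\geq a_n=0.$$
Then $\mathcal L$ is the tensor product of $\cO_P(b)$ and the pullback of $\cO_{\PP^1}(a)$, where $a\geq 1$ by ampleness. The Newton polytope of $X$ is
$$\Delta=\Bigl\{(i,m)\in \R^{1+n}_{\geq 0}\ \Bigm|\ |m|\leq b,\ \ i\leq a+a_0(b-|m|)+\sum_{r=1}^na_rm_r\Bigr\}.$$
If $a_0\geq 1$, then the upper bound for $i$ is at least $4-|m|$, so that $\Delta$ contains $\Pi_n$. If $a_0=0$, then $a\geq 2$, and the unimodular affine transformation $(i,m)\mapsto(i+|m|-2,\,m)$ maps $\Pi_n$ into $\Delta$. In both cases the result follows from Theorem \ref{theo:main}.
\end{proof}

\begin{coro}\label{coro:P1}
Let $n\geq 3$ and $a,b\geq 1$. A very general divisor of bidegree $(a,b)$ in $\PP^1_k\times\PP^n_k$ is stably rational if and only if $a=1$ or $b\leq 2$.\qed
\end{coro}

\begin{rema}\label{rema:limits}
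We do not know how to extend the classification in Theorem \ref{theo:bundle} to nef line bundles, that is, to $a=0$. Take $b=3$ and $a=0$. If $\sum a_r=1$, then $X$ is birational to a cubic hypersurface. If $\sum a_r=2$, it is birational to the intersection of a cubic with a quadric of rank $3$ or $4$. Our results do not decide the stable rationality of either family.
\end{rema}

\subsection{Products with a base of higher dimension}
Since $G$ has few monomials, some of its variables can be moved into the base.

\begin{prop}\label{prop:product}
Let $l\geq 1$ and $m\geq l+3$. For $a\geq 2$ and $b\geq 3$, a very general divisor of bidegree $(a,b)$ in $\PP^l_k\times\PP^m_k$ is not retract rational.
\end{prop}
\begin{proof}
We take $n=l+m-1$, so that $j=l+m-4\geq 2l-1$. We make the unimodular monomial substitution $\eta_i=s\bar\eta_i$; accordingly, we write $z_i=s\bar z_i$, with $\bar z_j=1$. As the support of $\Phi$ lies in $\Pi_n$, the quotient $\Phi/s^2$ is a polynomial of degree at most $2$ in $s$ and at most $3$ in $(\bar\eta_1,\bar\eta_2,\bar\eta_3)$. Moreover,
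$$\frac{s^{-1}G}{s^2}=\bar z_0^3-(s+2)\bar z_0\bar z_1^2-\sum_{i=2}^j\bar z_{i-1}\bar z_i^2.$$
We regard $s,\bar z_2,\bar z_4,\ldots,\bar z_{2l-2}$ as affine coordinates on $\PP^l$, and the remaining $m$ variables as affine coordinates on $\PP^m$. Both polynomials then have bidegree at most $(2,3)$. The result follows from Proposition \ref{prop:degen} with $e=-1$.
\end{proof}

\end{document}
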